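\documentclass[11pt, reqno]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem*{remarks}{Remarks}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Rot}{{\rm Rot}}
\newcommand{\rv}{{\rm rv}}
\newcommand{\inter}{{\rm int}\,}
\newcommand{\Pt}{P_{\rm top}}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\HC}{{\rm HC}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\tf}{\tilde f}
\newcommand{\tM}{\widetilde M}

\title{Localized entropy and equilibrium states for surface diffeomorphisms}
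\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the entropy of a surface map as a function of the rotation vector, without any hyperbolicity assumption. Let $f$ be a $C^\infty$ diffeomorphism of the two-torus, isotopic to the identity, whose rotation set has non-empty interior. We show that for every interior vector, apart from a discrete set of rational ones, exactly one ergodic measure has maximal entropy among those with this rotation vector. This measure is Bernoulli and exponentially mixing, and its entropy is a real-analytic, strictly concave function of the vector. If $f$ is transitive, then there are no exceptional vectors and the localized variational principle holds on the whole rotation set. We obtain the same results in higher genus and for maps isotopic to Dehn twists, including every standard map without rotational invariant circles. The main step is a theorem about homeomorphisms: the pressure of the displacement never freezes.
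\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
A rotation set lists the asymptotic velocities of a dynamical system. The localized entropy tells how much entropy each velocity carries, and a localized equilibrium state is a measure which achieves this amount. For uniformly hyperbolic systems these objects are well understood in the interior of the rotation set, see \cite{BL,GeM,Je,KW1}. Kucherenko and Wolf \cite{KW2} placed them in a general framework. They defined the localized pressure and proved a variational principle for it under an ergodic approximation hypothesis. For systems with strong thermodynamic properties they showed that every interior rotation vector of a H\"older potential has a unique localized measure of maximal entropy.

The classical rotation set, that of a map of the two-torus, is not covered by this theory. A smooth torus map may have elliptic islands, homoclinic tangencies or infinitely many sinks. If its rotation set has interior, then its entropy is positive \cite{LM}, every interior vector belongs to an ergodic measure \cite{MZ}, and every rational interior vector belongs to a periodic orbit \cite{Fr}. It is natural to ask whether entropy singles out one measure for each vector, and how the entropy of that measure depends on the vector. This paper answers both questions.

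Buzzi, Crovisier and Sarig \cite{BCS1,BCS2,BCS3} have developed a thermodynamic formalism for arbitrary $C^\infty$ surface diffeomorphisms. It applies to a H\"older potential as long as its equilibrium states have positive entropy. For the linear combinations $t\cdot\Phi$ of the components of the displacement $\Phi$, this is automatic only when $t$ is small. To reach all interior rotation vectors one needs all $t$, and for large $t$ the system might \emph{freeze}: the pressure might equal the largest average of the potential. General H\"older potentials can freeze, for instance in the presence of an indifferent fixed point. We prove that the displacement never does, and that a single homoclinic class carries the entropy in all directions.

Saddles whose invariant manifolds spread over the whole covering space were found by Addas-Zanata \cite{AZ2} on the torus and by Addas-Zanata and Jacoia \cite{AZJ} in higher genus. They are the precursors of the homoclinic class used here. In a related direction, Crovisier, Garc\'ia-Sassi, Lima and Tal \cite{CGLT} study measures of maximal entropy for monotone factors of smooth surface diffeomorphisms. We claim nothing new about the unconstrained problem $t=0$.

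\subsection{Basic definitions and statement of the results}
Let $f$ be an orientation preserving homeomorphism of a closed connected oriented surface $M$. Let $\omega=(\omega_1,\dots,\omega_m)$, $m\ge1$, be smooth closed $1$-forms with integer periods whose cohomology classes are linearly independent and fixed by $f$. Integration of $\omega$ defines a map $u:M\to\bT^m=\bR^m/\bZ^m$. The map $u\circ f-u$ is null-homotopic, so it lifts to a continuous potential
\[
\Phi:M\to\bR^m,
\]
which we call the \emph{displacement}. It is unique up to an integer vector. If $f$ is isotopic to the identity of $\bT^2$ and $\omega=(dx,dy)$, then $\Phi=F-{\rm id}$ for a lift $F$ of $f$ to the plane.

Let $\cM$ be the set of invariant Borel probability measures. The \emph{rotation vector} of $\mu\in\cM$ is $\rv(\mu)=\int\Phi\,d\mu$, and the \emph{rotation set} is the compact convex set $\Rot(\Phi)=\{\rv(\mu):\mu\in\cM\}$. We write
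\[
\beta(t)=\max_{w\in\Rot(\Phi)}t\cdot w,\qquad \delta(w)=\dist(w,\partial\Rot(\Phi)).
\]
Following \cite{KW2}, for continuous $\varphi:M\to\bR$ and $w\in\Rot(\Phi)$ we put
\[
P_{\rm m}(\varphi,\Phi,w)=\sup\Big\{h_\mu(f)+\int\varphi\,d\mu:\ \mu\in\cM,\ \rv(\mu)=w\Big\}.
\]
A measure attaining the supremum is a \emph{localized equilibrium state} of $\varphi$ at $w$. The \emph{localized entropy} is $H(w)=P_{\rm m}(0,\Phi,w)$. Its topological counterpart is
\[
\Pt(0,\Phi,w)=\lim_{r\to0}\lim_{\epsilon\to0}\limsup_{n\to\infty}\frac1n\log N(n,\epsilon,w,r).
\]
Here $N(n,\epsilon,w,r)$ is the largest cardinality of an $(n,\epsilon)$-separated set on which $|\frac1nS_n\Phi-w|<r$, and $S_n\Phi=\sum_{k=0}^{n-1}\Phi\circ f^k$. The classical topological pressure of a potential $\psi$ is denoted by $\Pt(\psi)$.

\begin{definition}
We say that $f$ is \emph{filling} if $\Rot(\Phi)$ has non-empty interior and there is a finite invariant set $K$, possibly empty, such that the isotopy class of $f$ relative to $K$ is pseudo-Anosov.
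\end{definition}

This is a condition on the rotational behavior of $f$ and involves no hyperbolicity of $f$ itself. It is known to hold in each of the following cases.
\begin{enumerate}
\item[(a)] $M=\bT^2$, $f$ is isotopic to the identity, $\omega=(dx,dy)$, and $\Rot(\Phi)$ has non-empty interior \cite{Fr,LM}.
\item[(b)] $M=\bT^2$, $f$ is isotopic to a Dehn twist $(x,y)\mapsto(x+ky,y)$ with $k\ne0$, $\omega=dy$, and $\Rot(\Phi)$ is not a point \cite{Do,AZ1}. By \cite{AZTG} and Birkhoff's invariant curve theorem, this includes the standard map at every parameter for which it has no rotational invariant circle.
\item[(c)] $M$ has genus at least two, $f$ is isotopic to the identity, $\omega$ represents a basis of $H^1(M,\bZ)$, and the set of rotation vectors of ergodic measures has non-empty interior \cite{GuM}.
\end{enumerate}

The inequality $\Pt(t\cdot\Phi)\ge\beta(t)$ is trivial. Our first result says that it is always strict. No smoothness is needed.

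\begin{thmA}
Let $f$ be a filling homeomorphism. There are $C,c>0$ such that
\begin{equation}\label{gap}
\Pt(t\cdot\Phi)\ge\beta(t)+e^{-C(1+|t|)}\qquad\text{for all }t\in\bR^m,
\end{equation}
and
\begin{equation}\label{lower}
H(w)\ge c\,\delta(w)\log\Big(1+\frac1{\delta(w)}\Big)\qquad\text{for all }w\in\inter\Rot(\Phi).
\end{equation}
\end{thmA}

The main result of the paper concerns smooth maps.

\begin{thmB}
Let $f$ be a filling $C^\infty$ diffeomorphism. There are ergodic measures $\mu_w$ with $\rv(\mu_w)=w$, one for each $w\in\inter\Rot(\Phi)$, and a set $\cD\subset\bQ^m\cap\inter\Rot(\Phi)$ without accumulation points in $\inter\Rot(\Phi)$, such that the following holds.
\begin{enumerate}
\item[(i)] If $w\notin\cD$, then every other ergodic measure with rotation vector $w$ has smaller entropy than $\mu_w$.
\item[(ii)] The function $H_*(w)=h_{\mu_w}(f)$ is real-analytic and has negative definite Hessian. Its gradient is a diffeomorphism from $\inter\Rot(\Phi)$ onto $\bR^m$, and \eqref{lower} holds for $H_*$.
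\item[(iii)] All $\mu_w$ have the same support. Each is Bernoulli and has exponential decay of correlations for H\"older observables. Under $\mu_w$, the vectors $(S_n\Phi-nw)/\sqrt n$ converge in law to the centered Gaussian with covariance $(-D^2H_*(w))^{-1}$.
\end{enumerate}
\end{thmB}

The conclusion implies that the rotation vectors of ergodic measures fill an open set. Hence the hypotheses on the rotation set in (a), (b) and (c) cannot be weakened. For the standard map, Theorem B gives a canonical random walk of the momentum for each admissible mean drift, at all parameters without rotational invariant circles.

Next, we allow non-ergodic competitors, as in the definition of localized equilibrium states.

\begin{thmC}
Let $f$ be a filling $C^\infty$ diffeomorphism. There is $C'>0$ such that the following holds for every $w\in\inter\Rot(\Phi)$ and every H\"older potential $\varphi$ with $\|\varphi\|_\infty\le e^{-C'/\delta(w)}$, in particular for $\varphi\equiv0$.
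\begin{enumerate}
\item[(i)] Localized equilibrium states of $\varphi$ at $w$ exist. For some $t\in\bR^m$ they are all convex combinations of the ergodic equilibrium states of $\varphi+t\cdot\Phi$. The latter are finite in number and have positive entropy.
\item[(ii)] If $f$ is topologically transitive, then $\varphi$ has exactly one localized equilibrium state at $w$, and it is Bernoulli.
\end{enumerate}
Moreover, if $f$ is topologically transitive, then one may take $\cD=\emptyset$, we have $H=H_*$ on $\inter\Rot(\Phi)$, the function $t\mapsto\Pt(t\cdot\Phi)$ is real-analytic on $\bR^m$, and
\[
\Pt(0,\Phi,w)=H(w)\qquad\text{for all }w\in\Rot(\Phi).
\]
\end{thmC}

Example \ref{ex} shows that without transitivity the set $\cD$ may be non-empty, and there may be interior vectors with no ergodic localized equilibrium state.

The proofs rest on a specification property for the displacement (Proposition \ref{spec}): the displacements of arbitrary orbit segments can be concatenated, with a bounded error per segment. We derive it from the pseudo-metrics which Handel \cite{Ha} used for global shadowing. It lets us interrupt the fastest orbits with frequency $\epsilon$. This costs $O(\epsilon)$ in speed and gains entropy of order $\epsilon\log(1/\epsilon)$. The same comparison of cost and gain underlies the pressure gap for rank one geodesic flows in \cite{BCFT}.

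The plan of the paper is the following. Section 2 sets up the geometry of the pseudo-Anosov model. In Section 3 we prove the specification property and Theorem A. In Section 4 we identify the relevant homoclinic class and prove Theorems B and C.

\section{Preliminaries}

From now on $f$ is a filling homeomorphism. If $\gamma$ is a path in $M$ from $x$ to $y$, then
\begin{equation}\label{path}
S_n\Phi(y)-S_n\Phi(x)=\int_{f^n\gamma}\omega-\int_\gamma\omega .
\end{equation}
Indeed, the two sides agree modulo $\bZ^m$, vary continuously as $y$ moves along $\gamma$, and vanish at the start. If $f^nx=x$, then $S_n\Phi(x)\in\bZ^m$. Thus the rotation vector $\rv(O)$ of a periodic orbit $O$ is rational. The \emph{width} of a curve in $M$ is the supremum of $|\int_{\gamma}\omega|$ over its compact subpaths $\gamma$.

Let $A$ be a pseudo-Anosov representative of the class of $f$ relative to $K$. Its foliations may have one-pronged singularities at $K$, which we remove by passing to a branched cover. If $K\neq\emptyset$, then $\pi_1(M\setminus K)$ is free, and so it has a characteristic subgroup of finite index which contains none of the small loops around the points of $K$. The corresponding cover extends to a finite branched cover $M'\to M$ with local degree at least two over $K$. If $K=\emptyset$, let $M'=M$. The map $f$ and the isotopy from $f$ to $A$ lift to $M'$. The lift of $A$ is a pseudo-Anosov map of $M'$ without one-pronged singularities.

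Let $\tM$ be the universal cover of $M'$, let $\Gamma$ be its deck group, and let $\pi:\tM\to M$ be the projection. Choose lifts $\tf$ and $\tilde A$ to $\tM$ which are joined by the lifted isotopy. We use the following standard facts, see \cite{FLP,Ha,St}.
\begin{enumerate}
\item[(G1)] The two measured foliations define a complete singular flat metric $d$ on the plane $\tM$. It is CAT(0), and $\Gamma$ acts cocompactly by isometries.
\item[(G2)] Let $d_u(a,b)$ be the infimum, over all paths from $a$ to $b$, of the variation of the path in the unstable direction. Define $d_s$ in the same way with the stable direction. Geodesics realize both infima, and $\max(d_u,d_s)\le d\le d_u+d_s$.
\item[(G3)] For some $\lambda>1$, the map $\tilde A$ multiplies $d_u$ by $\lambda$ and $d_s$ by $\lambda^{-1}$.
\item[(G4)] In $M'$ no leaf of either foliation joins two singularities, and every infinite half-leaf is dense.
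\end{enumerate}

By compactness of $M'$ there is $C_0$ such that $d(\tf^{\pm1}a,\tilde A^{\pm1}a)\le C_0$ for all $a\in\tM$, and
\begin{equation}\label{lip}
\Big|\int_{\pi\gamma}\omega\Big|\le C_0\big(1+d(a,b)\big)
\end{equation}
for every path $\gamma$ in $\tM$ from $a$ to $b$. Together with \eqref{path} this gives
\begin{equation}\label{dist}
|S_n\Phi(\pi a)-S_n\Phi(\pi b)|\le C_0\big(2+d(a,b)+d(\tf^na,\tf^nb)\big).
\end{equation}
Fix $r\ge1$ with $(1-\lambda^{-1})r\ge2C_0$. By (G3),
\begin{equation}\label{cone}
\begin{aligned}
d_s(a,b)\le r\ &\Longrightarrow\ d_s(\tf a,\tf b)\le r,\\
d_u(a,b)\ge r\ &\Longrightarrow\ d_u(\tf a,\tf b)\ge d_u(a,b).
\end{aligned}
\end{equation}
The same holds for $\tf^{-1}$ with $d_u$ and $d_s$ interchanged. A compact path in $\tM$ is called a \emph{$u$-path} if its $d_s$-diameter is at most $r$, and an \emph{$s$-path} if its $d_u$-diameter is at most $r$. By \eqref{cone}, $\tf$ maps $u$-paths to $u$-paths, and $\tf^{-1}$ maps $s$-paths to $s$-paths.

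\section{Localized pressure}

\subsection{Specification for the displacement}
We first show that long $u$-paths and long $s$-paths always meet on the surface.

\begin{lemma}\label{cross}
There is $D>15r$ with the following property. If $\gamma$ is a $u$-path and $\sigma$ is an $s$-path, both of $d$-diameter at least $D$, then some $\Gamma$-translate of $\gamma$ meets $\sigma$.
\end{lemma}

\begin{proof}
We claim that there are $\ell,\epsilon>0$ as follows. If $I$ and $J$ are geodesics of length $\ell$, the $d_s$-length of $I$ is at most $\epsilon$, and the $d_u$-length of $J$ is at most $\epsilon$, then some translate of $I$ crosses $J$ transversally at a non-singular point.

Suppose not, and take counterexamples $I_k,J_k$ with $\ell=k$ and $\epsilon=1/k$. Translate their initial points into a compact set and pass to a subsequence. They converge to geodesic rays $I$ and $J$ which run along unstable and stable leaves, respectively. By (G4) each ray meets at most one singularity, and so ends with a half-leaf which is dense in $M'$. Hence a translate of $I$ crosses $J$ transversally at a non-singular point. Near that point all geodesics are straight segments, so the crossing persists for $I_k$ and $J_k$ when $k$ is large. This contradiction proves the claim.

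Choose $D>15r$ so large that a segment of length $D/3$ contains more than $r/\epsilon$ disjoint segments of length $\ell$. Passing to subpaths, we may assume that the endpoints $a,b$ of $\gamma$ and the endpoints $a',b'$ of $\sigma$ satisfy $d(a,b)\ge D$ and $d(a',b')\ge D$. By (G2) the geodesic $[a,b]$ has $d_s$-length at most $r$. Therefore its middle third contains a segment of length $\ell$ with $d_s$-length at most $\epsilon$. The analogous statement holds for $[a',b']$. After translating $\gamma$, the two geodesics cross transversally at a point $o$ which lies in both middle thirds. By uniqueness of geodesics, $o$ is their only common point.

Parametrize $\gamma$ and $[a,b]$ by $[0,1]$, and join points with equal parameters by geodesics. This is a homotopy from $\gamma$ to $[a,b]$ with fixed endpoints. Every point of $\gamma\cup[a,b]$ lies within $d_s$-distance $r$ of $a$. By (G2), the whole homotopy lies within $d_s$-distance $3r$ of $a$, hence within $d_s$-distance $4r$ of $o$. On the other hand,
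\[
d_s(a',o)\ge d(a',o)-d_u(a',o)\ge D/3-r>4r,
\]
and likewise for $b'$. So the homotopy avoids $a'$ and $b'$. In the same way, $\sigma$ is homotopic to $[a',b']$ by a homotopy which avoids $a$ and $b$. Thus the intersection number modulo $2$ of $\gamma$ and $\sigma$ is defined and equals that of the two geodesics, which is one. In particular $\gamma$ meets $\sigma$.
\end{proof}

\begin{proposition}\label{spec}
There is $C_1>0$ with the following property. Let $x_0,x_1,\ldots\in M$ and $n_0,n_1,\ldots\ge1$, and put $N_i=n_0+\dots+n_{i-1}$. Then there is $y\in M$ such that
\[
\big|S_{n_i}\Phi(f^{N_i}y)-S_{n_i}\Phi(x_i)\big|\le C_1\qquad\text{for all }i\ge0.
\]
\end{proposition}

\begin{proof}
Call a $u$-path \emph{admissible} if its $d_u$-diameter equals $D$. Its $d$-diameter then lies between $D$ and $D+r$. An unstable segment of $\tilde A$ of length $D$ is admissible. Put $C_1=4C_0(1+D+r)$. We claim that for every admissible $\gamma$, every $x\in M$ and every $n\ge1$ there is a subpath $\gamma'$ of $\gamma$ such that
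\begin{equation}\label{step}
\tf^n\gamma'\text{ is admissible},\qquad |S_n\Phi-S_n\Phi(x)|\le C_1\ \text{ on }\pi\gamma'.
\end{equation}

Choose $a\in\pi^{-1}(x)$. Let $\tau$ be a geodesic of length $D$ which starts at $\tf^na$ and runs along stable leaves of $\tilde A$. By \eqref{cone} for the inverse map, $\tf^{-n}\tau$ is an $s$-path of $d_s$-diameter at least $D$. Let $\sigma$ be an initial part of it with $d_s$-diameter $D$. By Lemma \ref{cross} there are $b\in\sigma$ and $b'\in\gamma$ with $\pi b=\pi b'$. We have $d(a,b)\le D+r$ and $d(\tf^na,\tf^nb)\le D$. So \eqref{dist} gives
\[
|S_n\Phi(\pi b')-S_n\Phi(x)|\le C_1/2 .
\]
By \eqref{cone}, $\tf^n\gamma$ is a $u$-path of $d_u$-diameter at least $D$. Enlarging a parameter interval continuously, we find a subpath $\gamma'$ through $b'$ such that $\tf^n\gamma'$ has $d_u$-diameter exactly $D$. Both $\gamma'$ and $\tf^n\gamma'$ have $d$-diameter at most $D+r$. By \eqref{dist}, $S_n\Phi$ varies by at most $C_1/2$ on $\pi\gamma'$. This proves \eqref{step}.

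Now start with any admissible $\gamma$. Apply the claim with $(x_0,n_0)$, then apply it to $\tf^{n_0}\gamma'$ with $(x_1,n_1)$, and so on. We obtain nested compact subpaths of $\gamma$. The projection $y$ of a common point has the required property.
\end{proof}

\begin{corollary}\label{dev}
For every unit vector $\theta$ and every $n\ge0$ we have $\theta\cdot S_n\Phi\le n\beta(\theta)+C_1$.
\end{corollary}

\begin{proof}
Let $n\ge1$ and $x\in M$, and apply Proposition \ref{spec} with $x_i=x$ and $n_i=n$. Any accumulation point $\mu$ of the empirical measures of $y$ satisfies $\theta\cdot S_n\Phi(x)-C_1\le n\,\theta\cdot\rv(\mu)\le n\beta(\theta)$.
\end{proof}

In case (a), Corollary \ref{dev} is the bounded deviation theorem of Addas-Zanata \cite{AZ3} and Le Calvez and Tal \cite{LT}. For higher genus compare \cite{AZJ}.

\subsection{The pressure gap}
Since $\Rot(\Phi)$ has interior, there is $\kappa>0$ such that
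\begin{equation}\label{kappa}
\beta(\theta)+\beta(-\theta)\ge\kappa\qquad\text{for all unit vectors }\theta.
\end{equation}

\begin{proposition}\label{prod}
There is $C>0$ such that for every $t\in\bR^m$ there is an ergodic measure $\nu$ with
\begin{equation}\label{free}
h_\nu(f)+t\cdot\rv(\nu)\ge\beta(t)+e^{-C(1+|t|)}
\end{equation}
and
\begin{equation}\label{spread}
\sup_{n\ge1}\ \sup_{x,x'\in{\rm supp}\,\nu}|S_n\Phi(x)-S_n\Phi(x')|=\infty .
\end{equation}
\end{proposition}

\begin{proof}
Write $t=|t|\theta$ with $|\theta|=1$, and define the \emph{deficit}
\[
\Delta_n=n\beta(\theta)-\theta\cdot S_n\Phi .
\]
It is additive along orbits, and $\Delta_n\ge-C_1$ by Corollary \ref{dev}. Integrating against measures which maximize and minimize $\theta\cdot\rv$, we see that for each $n$ there is a point with $\Delta_n\le0$ and a point with $\Delta_n\ge n\kappa$. Fix an integer $L$ with $L\kappa\ge4C_1+1$. Put $g=f^L$ and $C_2=C_1+2L\|\Phi\|_\infty$. These constants do not depend on $t$. Consider the disjoint compact sets
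\[
E_0=\{\Delta_L\le3C_1\},\qquad E_1=\{\Delta_L\ge3C_1+1\}.
\]

Let $0<\epsilon<1$, and let $\xi=(\xi_i)_{i\ge0}$ be a generic point of the Bernoulli measure $b_\epsilon$ on binary sequences which gives probability $\epsilon$ to the symbol $1$. Cut $\xi$ into single symbols $1$ and maximal runs of zeros. To a run of $k$ zeros assign an orbit segment of length $kL$ with $\Delta_{kL}\le0$. To a symbol $1$ assign a segment of length $L$ with $\Delta_L\ge L\kappa$. Let $y$ be the point given by Proposition \ref{spec} for these segments.

During a run of zeros the orbit of $y$ has total deficit at most $C_1$. Consider one block of length $L$ within the run. The parts of the run before and after it have deficit at least $-C_1$ each, so the block has deficit at most $3C_1$. During a symbol $1$ the deficit is at least $L\kappa-C_1\ge3C_1+1$ and at most $2L\|\Phi\|_\infty$. Hence $g^iy\in E_{\xi_i}$ for all $i\ge0$. Moreover, each run of zeros is followed by a $1$, so
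\begin{equation}\label{cost}
\Delta_{kL}(y)\le C_2\,\#\{i<k:\xi_i=1\}\qquad\text{whenever }\xi_{k-1}=1.
\end{equation}

Let $\nu'$ be an accumulation point of the measures $\frac1k\sum_{i<k}\delta_{g^iy}$ along the times $k$ in \eqref{cost}. It is $g$-invariant, it satisfies $\int\Delta_L\,d\nu'\le C_2\epsilon$, and it is carried by the compact set $\bigcap_{i\ge0}g^{-i}(E_0\cup E_1)$. On this set the itinerary map is continuous, and it sends $\nu'$ to $b_\epsilon$. Since $b_\epsilon$ is ergodic, almost every ergodic component of $\nu'$ is also sent to $b_\epsilon$. Choose such a component $\nu''$ with $\int\Delta_L\,d\nu''\le C_2\epsilon$, and put $\nu=\frac1L\sum_{j<L}f^j_*\nu''$. Then $\nu$ is ergodic for $f$, and
\[
h_\nu(f)\ge\frac\epsilon L\log\frac1\epsilon,\qquad \theta\cdot\rv(\nu)\ge\beta(\theta)-\frac{C_2\epsilon}L .
\]
Taking $\epsilon=e^{-1-C_2|t|}$, we get $h_\nu(f)+t\cdot\rv(\nu)\ge\beta(t)+\epsilon/L$. This gives \eqref{free}.

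Finally, for each $k$ the support of $\nu''$ contains a point whose itinerary begins with $k$ zeros and a point whose itinerary begins with $k$ ones. The values of $\Delta_{kL}$ at these points differ by at least $k$. This gives \eqref{spread}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Inequality \eqref{gap} follows from \eqref{free} and the variational principle. The function $H$ is concave. If $\htop(f)=\infty$, it is therefore infinite on $\inter\Rot(\Phi)$, and there is nothing more to prove.

Otherwise, let $-t$ be a supergradient of $H$ at an interior point $w$. Then $\Pt(t\cdot\Phi)=\sup_v(H(v)+t\cdot v)=H(w)+t\cdot w$. Since $\beta(t)-t\cdot w\ge|t|\delta(w)$, we obtain from \eqref{gap} that
\begin{equation}\label{leg}
H(w)\ge|t|\,\delta(w)+e^{-C(1+|t|)} .
\end{equation}
Write $\delta=\delta(w)$. If $|t|\ge\frac1{2C}\log(1+1/\delta)$, the first term gives \eqref{lower}. If not, the second term is at least $e^{-C}(1+1/\delta)^{-1/2}$. This also gives \eqref{lower}, because $\delta\,(1+1/\delta)^{1/2}\log(1+1/\delta)$ is bounded on $(0,\infty)$.
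\end{proof}

\section{Equilibrium states}

In this section $f$ is a filling $C^\infty$ diffeomorphism. In particular $\Phi$ is smooth and $\htop(f)<\infty$.

\subsection{Results from smooth ergodic theory}
Two periodic orbits of saddle type are \emph{homoclinically related} if the unstable manifold of each meets the stable manifold of the other transversally at some point. By means of Pesin's invariant manifolds, this equivalence relation extends to ergodic hyperbolic measures of saddle type. The \emph{homoclinic class} $\HC(O)$ is the closure of the union of the orbits related to $O$. It lies in the closures of both $W^u(O)$ and $W^s(O)$. Its \emph{period} is the greatest common divisor of the periods of the orbits related to $O$.

The following facts hold for every $C^\infty$ diffeomorphism of a closed surface.
\begin{enumerate}
\item[(S1)] The entropy map is upper semi-continuous \cite{N}. Every ergodic measure of positive entropy is hyperbolic of saddle type. It is related to a periodic orbit $O$ which lies in a horseshoe, and it is supported in $\HC(O)$ \cite{Ka,BCS1}.
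\item[(S2)] If $O$ and $O'$ are not related, then $\HC(O)\cap\HC(O')$ has zero topological entropy. For each $\chi>0$, only finitely many pairwise unrelated orbits have a homoclinic class of entropy at least $\chi$. If $f$ is topologically transitive, then all ergodic measures of positive entropy are related to each other \cite{BCS1}.
\item[(S3)] A H\"older potential has at most one ergodic hyperbolic equilibrium state related to a given orbit $O$. Its support is $\HC(O)$, and it is Bernoulli if the period of $\HC(O)$ is one \cite[Section 3]{BCS1}.
\item[(S4)] Let $\gamma$ be a $C^\infty$ curve. The stable leaves of a horseshoe which are tangent to $\gamma$ at some point form a set of transverse Hausdorff dimension zero. The stable leaves through any non-empty open subset of the horseshoe have positive transverse dimension. This is the dynamical Sard theorem \cite[Section 4]{BCS1}.
\item[(S5)] Suppose that a H\"older potential $\psi$ has a unique equilibrium state $\mu$, and that $\mu$ is mixing and has positive entropy. Let $\Psi:M\to\bR^m$ be H\"older, and put $Q(s)=\Pt(\psi+s\cdot\Psi)$. Then $Q$ is real-analytic near $0$. If $D^2Q(0)(\theta,\theta)=0$, then $Q$ is affine on the line $\bR\theta$ near $0$. The measure $\mu$ has exponential decay of correlations for H\"older observables, and $\Psi$ satisfies the central limit theorem under $\mu$ with covariance $D^2Q(0)$.
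\end{enumerate}

Fact (S5) combines three results, as follows. Let $\nu_k$ be ergodic measures whose free energies tend to $\Pt(\psi)$. By upper semi-continuity and uniqueness, $\nu_k\to\mu$, and hence $h_{\nu_k}(f)\to h_\mu(f)>0$. By \cite{BCS2}, the Lyapunov exponents of $\nu_k$ then converge to those of $\mu$. By \cite{BCS3}, this continuity of exponents implies that $f$ is strongly positively recurrent for $\psi$. Consequently, the ergodic measures of almost maximal free energy are coded by an irreducible countable Markov shift on which $\psi$ is strongly positively recurrent. These measures include the ergodic equilibrium states of all potentials near $\psi$. The assertions of (S5) are the standard consequences of the spectral gap on such a shift, see \cite{CS,BCS3}.

\subsection{The essential homoclinic class}
We call a saddle orbit $O$ \emph{wide} if the stable and unstable manifolds of all its points have infinite width.

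\begin{lemma}\label{narrow}
If $O$ is not wide, then $|S_n\Phi-n\,\rv(O)|$ is bounded on $\HC(O)$, uniformly in $n\ge1$. In particular, all invariant measures on $\HC(O)$ have the rational rotation vector $\rv(O)$.
\end{lemma}

\begin{proof}
Suppose that $W^u(p)$ has finite width for some $p\in O$. The stable case is identical. By \eqref{path}, the map $f$ changes widths by at most $2\|\Phi\|_\infty$. So the widths of the curves $W^u(q)$, $q\in O$, are bounded by some number $B$. For $x\in W^u(q)$, apply \eqref{path} to the unstable arc from $q$ to $x$. We get $|S_n\Phi(x)-S_n\Phi(q)|\le2B$ for all $n$. Moreover, $S_n\Phi(q)-n\,\rv(O)$ is a periodic sequence. Thus the bound holds on $W^u(O)$, and by continuity on $\HC(O)$.
\end{proof}

\begin{lemma}\label{wide}
Let $p$ and $q$ be points of wide orbits, and suppose that $p$ lies in a horseshoe. Then $W^u(q)$ and $W^s(p)$ have a transverse intersection.
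\end{lemma}

\begin{proof}
Put $D_1=C_0(1+D)$. We first show that two compact paths $\gamma,\sigma$ in $M$ must intersect if both have width at least $D_1$ and the diameters of $f^{-n}\gamma$ and $f^n\sigma$ tend to zero. Lift them to paths $\tilde\gamma,\tilde\sigma$ in $\tM$. For large $n$ the path $\tf^{-n}\tilde\gamma$ projects into a small disk, so it has diameter less than $r$ and is a $u$-path. Hence $\tilde\gamma$ is a $u$-path. Similarly, $\tilde\sigma$ is an $s$-path. By \eqref{lip} both have $d$-diameter at least $D$, and Lemma \ref{cross} shows that $\gamma$ meets $\sigma$.

Now choose a compact arc $\gamma\subset W^u(q)$ of width at least $D_1$. Let $\Lambda\ni p$ be a topologically mixing horseshoe for an iterate of $f$. Then $W^s(p)\cap\Lambda$ is dense in $\Lambda$. For $y\in\Lambda$, let $\sigma_y$ be the arc of $W^s(y)$ with center $y$ and length $\rho$. Fix $\rho$ so large that $\sigma_p$ has width greater than $D_1$. The arcs $\sigma_y$ depend continuously on $y$ in the $C^1$ topology. So for all $y\in\Lambda$ near $p$, the arc $\sigma_y$ has width greater than $D_1$, and therefore meets $\gamma$. By (S4), one of these intersections is transverse. Since $W^s(y)$ is a $C^1$ limit of $W^s(p)$ on compact arcs, $W^s(p)$ also meets $W^u(q)$ transversally.
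\end{proof}

\begin{proposition}\label{class}
There is a saddle orbit $O_*$ such that $X=\HC(O_*)$ has the following properties.
\begin{enumerate}
\item[(i)] The period of $X$ is one.
\item[(ii)] An ergodic measure of positive entropy which is not related to $O_*$ is related to an orbit that is not wide.
\item[(iii)] The function $P(t)=\Pt(f|_X,t\cdot\Phi)$ satisfies $P(t)\ge\beta(t)+e^{-C(1+|t|)}$ for all $t\in\bR^m$.
\end{enumerate}
\end{proposition}

\begin{proof}
The measures $\nu$ of Proposition \ref{prod} have positive entropy by \eqref{free}. By (S1), each of them is related to an orbit $O$ in a horseshoe and is supported in $\HC(O)$. By \eqref{spread} and Lemma \ref{narrow}, $O$ is wide. By Lemma \ref{wide}, any two wide orbits which lie in horseshoes are homoclinically related. Let $O_*$ be one of them. Then (ii) follows from (S1). All the measures $\nu$ are supported in $X$, which gives (iii).

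Let $p\in O_*$ have period $k$. If $k=1$, then (i) is clear. Otherwise, Lemma \ref{wide} gives a transverse intersection of $W^u(fp)$ and $W^s(p)$. A horseshoe containing $O_*$ and the orbit of this intersection has periodic orbits whose period is congruent to $-1$ modulo $k$. This proves (i).
\end{proof}

We call an ergodic measure of positive entropy \emph{essential} if it is related to $O_*$. By Proposition \ref{class}(ii) and Lemma \ref{narrow}, the remaining ergodic measures of positive entropy lie in homoclinic classes which have a single, rational, rotation vector.

\begin{proposition}\label{eq}
For every $t\in\bR^m$, the potential $t\cdot\Phi$ has a unique equilibrium state $\eta_t$ for $f|_X$. It is Bernoulli, has support $X$, and has exponential decay of correlations for H\"older observables. The function $P$ is real-analytic, its Hessian is positive definite, and $\nabla P(t)=\rv(\eta_t)$. Under $\eta_t$, the potential $\Phi$ satisfies the central limit theorem with covariance $D^2P(t)$.
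\end{proposition}

\begin{proof}
We reduce the problem on $X$ to a problem on $M$ by penalizing the distance to $X$. Fix $T>0$ and put $\chi=e^{-C(1+T)}$. Let $O$ be an orbit not related to $O_*$. By (S1), the invariant measures on $\HC(O)$ with entropy at least $\chi$ form a compact set. By (S2), none of them is supported in $X$, and the set is non-empty for only finitely many classes. Hence there is $\alpha>0$ such that
\[
\int\dist(x,X)\,d\nu(x)\ge\alpha
\]
for every ergodic $\nu$ which has entropy at least $\chi$ and is not essential.

Fix $B>\htop(f)/\alpha$. For $|t|<T$ consider the Lipschitz potential
\[
\psi_t=t\cdot\Phi-B\,\dist(\cdot,X).
\]
It has equilibrium states by (S1). Let $\nu$ be an ergodic one. Since $\psi_t=t\cdot\Phi$ on $X$, we have $\Pt(\psi_t)\ge P(t)\ge\beta(t)+\chi$. As $t\cdot\rv(\nu)\le\beta(t)$, it follows that
\[
h_\nu(f)-B\int\dist(x,X)\,d\nu(x)\ge\chi .
\]
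Therefore $h_\nu(f)\ge\chi$ and the integral is less than $\alpha$. So $\nu$ is essential.

By (S3) and Proposition \ref{class}(i), $\psi_t$ has exactly one equilibrium state $\eta_t$, which is Bernoulli and has support $X$. In particular $\Pt(\psi_t)=P(t)$. Every equilibrium state of $t\cdot\Phi$ for $f|_X$ is thus an equilibrium state of $\psi_t$, and equals $\eta_t$. Now (S5), applied with $\psi=\psi_t$ and $\Psi=\Phi$, gives the analyticity of $P$, the decay of correlations and the central limit theorem. Since $P(t')\ge P(t)+(t'-t)\cdot\rv(\eta_t)$ for all $t'$, we have $\nabla P(t)=\rv(\eta_t)$. As $T$ was arbitrary, all this holds for every $t$.

Suppose that $D^2P(t)(\theta,\theta)=0$ for a unit vector $\theta$. By (S5) and analyticity, $s\mapsto P(t+s\theta)$ is affine on all of $\bR$. But by \eqref{kappa}, for $s>0$,
\[
P(t+s\theta)+P(t-s\theta)\ge\beta(t+s\theta)+\beta(t-s\theta)\ge s\kappa-2|t|\,\|\Phi\|_\infty ,
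\]
which is unbounded. This contradiction shows that the Hessian of the convex function $P$ is positive definite.
\end{proof}

\subsection{Localized equilibrium states}

\begin{proof}[Proof of Theorem B]
By Proposition \ref{eq}, $\nabla P$ is an injective real-analytic local diffeomorphism with values in $\Rot(\Phi)$. Its image is open, so it lies in $\inter\Rot(\Phi)$. Conversely, let $w\in\inter\Rot(\Phi)$. Then
\[
P(t)-t\cdot w\ge|t|\,\delta(w)+e^{-C(1+|t|)} .
\]
So the left side attains its minimum at some $t=t(w)$, and $\nabla P(t(w))=w$. Thus $\nabla P$ is a real-analytic diffeomorphism from $\bR^m$ onto $\inter\Rot(\Phi)$.

Put $\mu_w=\eta_{t(w)}$. Then $\rv(\mu_w)=w$ and $H_*(w)=P(t(w))-t(w)\cdot w$. Hence $H_*$ is real-analytic, and
\[
\nabla H_*(w)=-t(w),\qquad D^2H_*(w)=-\big(D^2P(t(w))\big)^{-1}.
\]
Also, $H_*$ satisfies \eqref{leg}, and therefore \eqref{lower}. This proves (ii), and (iii) follows from Proposition \ref{eq}.

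Let $\cD$ be the set of $w\in\inter\Rot(\Phi)$ for which there is an ergodic measure $\nu$ that is not essential and satisfies $\rv(\nu)=w$ and $h_\nu(f)\ge H_*(w)$. On a compact subset of $\inter\Rot(\Phi)$, the function $H_*$ is bounded below by a positive constant. By (S2), the corresponding measures $\nu$ lie in finitely many homoclinic classes. Each of these classes has a single rotation vector, which is rational. So $\cD\subset\bQ^m$, and $\cD$ meets every compact subset of $\inter\Rot(\Phi)$ in a finite set.

Finally, let $w\notin\cD$, and let $\nu$ be ergodic with $\rv(\nu)=w$ and $h_\nu(f)\ge H_*(w)$. Then $\nu$ is essential, so it is supported in $X$. Moreover, $h_\nu(f)+t(w)\cdot w\ge P(t(w))$. By the uniqueness in Proposition \ref{eq}, $\nu=\mu_w$. This proves (i).
\end{proof}

\begin{proof}[Proof of Theorem C]
Localized equilibrium states exist by upper semi-continuity of the entropy. The function $v\mapsto P_{\rm m}(\varphi,\Phi,v)$ is concave. Let $-t$ be a supergradient at $w$. Then
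\[
\Pt(\varphi+t\cdot\Phi)=P_{\rm m}(\varphi,\Phi,w)+t\cdot w .
\]
So the localized equilibrium states of $\varphi$ at $w$ are exactly the equilibrium states of $\varphi+t\cdot\Phi$ with rotation vector $w$.

Since $\|\varphi\|_\infty\le1$, the oscillation of $P_{\rm m}(\varphi,\Phi,\cdot)$ is at most $\htop(f)+2$. Hence $|t|\le(\htop(f)+2)/\delta(w)$. The function $\delta$ is bounded above, so we can choose $C'$, independently of $w$ and $\varphi$, such that $\|\varphi\|_\infty\le\frac13e^{-C(1+|t|)}$. By \eqref{gap}, every equilibrium state $\nu$ of $\varphi+t\cdot\Phi$ satisfies
\[
h_\nu(f)\ge e^{-C(1+|t|)}-2\|\varphi\|_\infty\ge\tfrac13e^{-C(1+|t|)} .
\]
By (S2) and (S3), there are only finitely many ergodic equilibrium states. Every equilibrium state is a convex combination of them. This proves (i).

Assume from now on that $f$ is topologically transitive. By (S2), every ergodic measure of positive entropy is essential. Then (S3) and Proposition \ref{class}(i) show that $\varphi+t\cdot\Phi$ has a unique equilibrium state, which is Bernoulli. This proves (ii). It also follows that $\cD=\emptyset$. For every $t$, the ergodic equilibrium states of $t\cdot\Phi$ have positive entropy by \eqref{gap}, so they are supported in $X$. Therefore $\Pt(t\cdot\Phi)=P(t)$, which is real-analytic, and $H=H_*$ on $\inter\Rot(\Phi)$.

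It remains to prove the variational principle. If $|\frac1nS_n\Phi-w|<\rho$ on a finite set $F$, then for every $t$,
\[
\#F\le e^{-n(t\cdot w-\rho|t|)}\sum_{x\in F}e^{t\cdot S_n\Phi(x)} .
\]
Hence $\Pt(0,\Phi,w)\le\inf_t\big(\Pt(t\cdot\Phi)-t\cdot w\big)$. The infimum equals $H(w)$, because $H$ is concave and upper semi-continuous.

For the reverse inequality, let first $w$ be an interior point. By Birkhoff's theorem, the set $\{|\frac1nS_n\Phi-w|<\rho\}$ has $\mu_w$-measure greater than $1/2$ for all large $n$. Katok's entropy formula \cite{Ka} then gives $\Pt(0,\Phi,w)\ge h_{\mu_w}(f)=H(w)$. Now let $w$ be a boundary point, and let $w_k\to w$ along a segment in the interior. Then $H(w_k)\to H(w)$, by concavity and upper semi-continuity. The function $\Pt(0,\Phi,\cdot)$ is upper semi-continuous by its definition. So $\Pt(0,\Phi,w)\ge\lim H(w_k)=H(w)$.
\end{proof}

The following example shows that transitivity cannot be omitted in Theorem C.

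\begin{example}\label{ex}
Let $\zeta:\bT\to[-1,1]$ be a smooth function which vanishes near $0$ and takes the values $\pm1$. Let $f_0$ be the composition of the shears $(x,y)\mapsto(x+\zeta(y),y)$ and $(x,y)\mapsto(x,y+\zeta(x))$ of $\bT^2$. It has fixed points with rotation vectors $(\pm1,\pm1)$, and it is the identity on a disk $U$ about the origin. Let $g$ be a $C^\infty$ diffeomorphism supported in $U$ with $\htop(g)>\htop(f_0)$, and put $f=f_0\circ g$. The rotation set of $f$ contains $[-1,1]^2$, so $f$ is filling.

An ergodic measure of $f$ with non-zero rotation vector gives no mass to $U$. It is therefore $f_0$-invariant and has entropy at most $\htop(f_0)$. By continuity, $H_*\le\htop(f_0)$ everywhere. On the other hand, $U$ carries an ergodic measure with rotation vector $0$ and entropy greater than $\htop(f_0)$. Hence $0\in\cD$. Since $H$ is continuous at $0$, we have $H(w)>\htop(f_0)$ for all small $w$. For small $w\neq0$, no localized equilibrium state of $\varphi\equiv0$ at $w$ is ergodic.
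\end{example}

\begin{remarks}
{\rm (i) }Fact {\rm (S5)} is needed only for Theorem B{\rm (ii)}, for the analyticity of the pressure, and for the decay of correlations and the central limit theorem. Indeed, uniqueness of $\eta_t$ and upper semi-continuity of the entropy already make $P$ differentiable. This suffices for the existence, the uniqueness and the Bernoulli property of $\mu_w$.\\
{\rm (ii) }We make no uniqueness claim at the boundary of the rotation set. There uniqueness can fail even for Lipschitz potentials on a full shift \cite{KW2}.
\end{remarks}

\end{document}
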